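# Transport theory yields a convergent renormalization group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Nakajima–Zwanzig projection, applied to one time scale after another, is an exact and convergent renormalization group transformation. It requires neither a truncation of perturbation theory nor the Markovian limit. We apply it to a degenerate impurity with marginal exchange couplings to a Fermi gas, in or out of equilibrium. We prove that the reduced dynamics stays close, for all times, to a Lindblad semigroup whose golden-rule rates are evaluated at the solution of the one-loop renormalization group equation. The ratio of bandwidth to temperature may be exponentially large in the inverse coupling. For the Kondo model this proves the relaxation law $\Gamma=\pi T/\ln^2(T/T_K)$.

## I. INTRODUCTION

Low-temperature transport coefficients are usually computed in two stages. Virtual excitations of high energy are first absorbed into renormalized couplings. These couplings are then inserted into a golden-rule formula for the real transitions of low energy. Both stages are approximations, and one would like a single controlled procedure that contains them.

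Rau [1] showed that the projection technique of Nakajima and Zwanzig [2] is a candidate. At second order and in the Markovian limit, his transport equation separates into a dissipative term and a term generated by an effective Hamiltonian. By dropping the former and iterating the latter he recovered one-loop renormalization group equations, much as in Anderson's scaling approach [3]. The argument does not bound the discarded orders, and dissipation takes no part in the flow. Rau left open what happens without the Markovian limit, or when populated modes are eliminated. He also asked whether transport coefficients are always obtained by exchanging bare for renormalized couplings.

Later work has followed two lines. The real-time renormalization group of Schoeller and König [4,5] gives a formally exact hierarchy for the kernel of the transport equation. Like related diagrammatic methods [6], it predicts logarithmically renormalized rates, but it is truncated without a bound on the remainder. The rigorous theory that began with Davies [7] does control the remainder, also for fermionic reservoirs and for all times [8–10]. It requires, however, a coupling that is small at fixed temperature and bandwidth, or else infrared-regular couplings [11]. In both cases the bare golden rule is correct at leading order. Rigorous flows for Kondo impurities have been obtained for hierarchical models in equilibrium [12]. We know of no proof that a running marginal coupling determines the rates of a real-time transport equation.

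The present paper gives such a proof. We eliminate the reservoir correlations scale by scale, each time by an exact projection, and show that all the resulting series converge. Consider an impurity with couplings $\lambda G^0$ to a Fermi gas of bandwidth $D$ and temperature $T$. Its reduced dynamics $\Phi_t$ then satisfies

$$\sup_{t\ge0}\big\|\Phi_t-\exp\big(t\,\mathcal D[\lambda G(s)]\big)\big\|\le C\,(\lambda+T/D),\qquad s=\lambda\ln(D/T).$$

Here $\mathcal D$ is the golden-rule generator and $G(s)$ solves the one-loop equation. The bound holds for $s$ of order one, where the bare rates are wrong by a finite factor. The precise statement is Theorem 1. The one-loop equation and the rates are familiar from perturbative work. What is new is the convergent transformation and the theorem that it proves.

Several ingredients are borrowed. A cutoff on the time argument of the reservoir correlations appears in Ref. [4]. The idea of removing the contour indices in a preliminary step is Schoeller's [5]. Determinant bounds [13], finite-range decompositions [14] and Wick-ordered couplings [15] come from constructive field theory. De Roeck and Kupiainen [16] used a rigorous renormalization in time for a diffusing particle, where the generated interactions are irrelevant.

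Section II sets up the projection and Sec. III the estimates that replace the usual approximations. Section IV combines them into a renormalization step. Section V applies this step to the impurity problem, Sec. VI gives examples, and Sec. VII concludes. We set $\hbar=k_B=1$.

## II. PROJECTION TECHNIQUE

Let $y(t)$ take values in a finite-dimensional Hilbert space $\mathcal V$, or in the operators on it, and vanish for $t<0$. The system is driven by Grassmann fields $\psi_a(t)$, $a=1,\dots,\nu$. A *vertex* is an operator

$$(Xy)(t)=\sum_{p\ \rm even}\sum_{\alpha}\int X_\alpha(dv,dx)\,\psi_{\alpha_1}(t-x_1)\cdots\psi_{\alpha_p}(t-x_p)\,y(t-v).\tag{1}$$

Each $\psi_{\alpha_j}$ is a field or its first derivative. The $X_\alpha$ are measures with values in the operators on $\mathcal V$, and $v\ge0$ is the *delay*. A vertex supported at $v=0$ is *instantaneous*. The *extent* $r$ of a term is the diameter of $\{0,v,x_1,\dots,x_p\}$. We use the submultiplicative norms

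$$\|X\|_{h,\sigma}=\sum_{p,\alpha}h^p\!\int e^{\sigma r}|X_\alpha|,\qquad |X|_h=\sum_{p,\alpha}h^p\!\int e^{-v}|X_\alpha|,\tag{2}$$

and write $\|X\|=\|X\|_{h,1}$. Integration from $0$ to $t$ is a vertex $I$ with $|I|_h=1$.

Different lists of measures can describe the same operator, because the fields anticommute and $\psi(t)-\psi(t')=\int_{t'}^t\dot\psi$. Wick's rule respects these relations, so we may pass between such lists. Norms always refer to the list at hand.

To eliminate part of the reservoir we substitute $\psi\to\psi+\xi$ and average over $\xi$ by Wick's rule. This defines a projector $\mathcal P$, with complement $\mathcal Q=1-\mathcal P$. We say that a covariance has *moment bound* $\kappa$ if every moment of $p$ fields has modulus at most $\kappa^p$. Then

$$\|\mathcal PX\|_{h,\sigma}\le\|X\|_{h+\kappa,\sigma},\tag{3}$$

and likewise for $|\cdot|_h$. Moment bounds add when covariances are added or subtracted.

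A stationary covariance $\delta_{ab}C_a(t-t')$ has a moment bound with

$$\kappa^2\le\max_a\int|\hat C_a(\omega)|(1+\omega^2)\,d\omega\le{\rm const}\cdot\max_a\|C_a\|_{H^3}.$$

Indeed, the Fourier integral writes the covariances of fields and derivatives as inner products. A moment is a Pfaffian, and the Gram–Hadamard inequality bounds its square. We fix one $\kappa\ge1$ that serves for all covariances below, and set $h=2\kappa$.

Our equations of motion have the form

$$y=z+My,\qquad M=IA+J,\tag{4}$$

with $A$ instantaneous. If $J=0$ and $z$ is the unit step function $\theta$, this says $\dot y=Ay$, $y(0)=1$. Inserting $1=\mathcal P+\mathcal Q$ between the factors of the geometric series gives the Nakajima–Zwanzig identity

$$\mathcal P\big[(1-M)^{-1}\big]=(1-M_{\rm eff})^{-1},\qquad M_{\rm eff}=\sum_{k\ge1}B_k(M,\dots,M),\tag{5}$$

where

$$B_k(X_1,\dots,X_k)=\mathcal PX_1\mathcal QX_2\cdots\mathcal QX_k\mathcal P .$$

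Each $B_k$ is a signed sum of $2^{k-1}$ products of averages. Hence all series converge absolutely if $|M|_{2h}<1/4$. For $k\ge2$, $B_k$ vanishes when its first or its last argument is field independent.

## III. ESTIMATES

### A. Finite memory

**Lemma 1.** *Suppose the covariance of $\xi$ vanishes at time differences larger than $1$. For $j\ge2$ let $\hat X_j$ be either $X_j$ or $IX_j$. Then*

$$\|B_k(X_1,\hat X_2,\dots,\hat X_k)\|_{h,4}\le2^{k-1}\prod_{j=1}^k e^5\|X_j\|_{2h,5}.\tag{6}$$

*Proof.* Fix one term in each $X_j$. It occupies a time interval of length $r_j$, which contains its fields and its input and output times. Each factor $I$ inserts a gap between the input time of one vertex and the output time of the next.

Enlarge every interval by $1/2$ on both sides, and suppose that their union is disconnected. The input and output times decrease with $j$. So for some $j$ the first $j$ intervals lie more than a distance $1$ from all the others. The averages factorize across this cut, and the $\mathcal Q$ standing there gives zero.

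Hence the union is connected and has length at most $r_*=\sum_j(r_j+1)$. This bounds both the extent of the result and the sum of the gaps. The integral over $k'$ gaps is at most $r_*^{k'}/k'!\le e^{r_*}$. Combining this with the weight $e^{4r_*}$ and with (3) proves (6). ∎

### B. Removal of the delay

The Markovian limit neglects the delay in a memory kernel $W$. Here the delay is moved into $J$ by an exact identity.

Consider a term of $W$, written as $W_v(t)\,y(t-v)$. Put

$$(\bar Wy)(t)=W_v(t+v)\,y(t),\qquad(\tilde Wy)(t)=-\int_{t-v}^tW_v(t'+v)\,y(t')\,dt',$$

and extend these definitions linearly. A shift of the integration variable gives

$$IW=I\bar W+\tilde W,\qquad\|\bar W\|_{h,\sigma}\le\|W\|_{h,\sigma},\qquad\|\tilde W\|_{h,\sigma}\le\|W\|_{h,\sigma+1}.\tag{7}$$

The bounds hold because extents do not grow and $v\le r\le e^r$. The vertex $\bar W$ is instantaneous, and $\tilde W=0$ if $W$ is instantaneous.

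### C. Change of the covariance

**Lemma 2.** *Let $\mathbb E$ and $\mathbb E^\circ$ be averages over stationary covariances whose convex combinations have moment bound $\kappa$. Suppose the difference of the covariances and its first two derivatives are bounded by $\vartheta(1+|t|)$. Then*

$$\big\|(\mathbb E-\mathbb E^\circ)X\big|_{\psi=0}\big\|\le C\vartheta\|X\|.\tag{8}$$

*Proof.* Interpolate linearly between the covariances. The derivative of a moment of $p$ fields has fewer than $p^2$ terms, each bounded by $\vartheta(1+r)\kappa^{p-2}$. Since $h=2\kappa$, we have $p^2\kappa^{p-2}(1+r)\le Ch^pe^r$. ∎

## IV. ANALYSIS

### A. The renormalization step

Fix $L=64$. We keep $A$ in the standard form

$$A=\mu+A_u+R,\qquad A_u=\tfrac12\sum_{ab}u_{ab}\,\psi_a(t)\psi_b(t).\tag{9}$$

Here $\mu$ is field independent, $u_{ab}=-u_{ba}$, and every term of $R$ contains a derivative or at least four fields. We put $\|u\|=\sum\|u_{ab}\|$ and $\zeta=\|R\|+\|J\|$. One step consists of four operations.

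*(i) Rescaling.* Enlarge the unit of time by $L$, and rescale the fields so that a covariance $1/t$ keeps its form. A term with $p$ fields, $q$ of them derivatives, is multiplied by $L^{1-p/2-q}$ in $A$ and by $L^{-p/2-q}$ in $J$. Extents are divided by $L$. Call the results $A_L$, $J_L$ and $M_L=IA_L+J_L$.

*(ii) Projection.* Average over a covariance that is diagonal in $a$ and has range $1$. By (5) and (7), $M_{\rm eff}=I\bar W+J_1$, where

$$W=\sum_kB_k(A_L,M_L,\dots,M_L),\qquad J_1=\tilde W+\sum_kB_k(J_L,M_L,\dots,M_L).$$

*(iii) Normalization.* Let $J_{10}$ be the field-independent part of $J_1$, and put $Z=(1-J_{10})^{-1}$. This convolution commutes with $I$. Therefore

$$(1-M_{\rm eff})^{-1}=(1-IA'-J')^{-1}Z,\qquad A'=\overline{Z\bar W},\quad J'=Z(J_1-J_{10})+\widetilde{Z\bar W}.\tag{10}$$

*(iv) Expansion.* In the terms of $A'$ with two undifferentiated fields, write

$$\psi_a(t_1)\psi_b(t_2)=\psi_a(t)\psi_b(t)+\Big(\int_t^{t_1}\dot\psi_a\Big)\psi_b(t_2)+\psi_a(t)\int_t^{t_2}\dot\psi_b ,$$

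and antisymmetrize the coefficient of the first term. This restores the form (9).

All four operations are exact.

### B. Convergence

**Lemma 3.** *There are constants $\delta,\epsilon_*,C>0$, depending only on $\kappa$ and $\nu$, with the following property. If $\|\mu\|\le\delta$ and $\|u\|,\zeta\le\epsilon\le\epsilon_*$, the step converges and is continuous in its data. Moreover*

$$\zeta'\le\tfrac12\zeta+C\epsilon^2,\qquad\|Z-1\|+\|\mu'-L\mu\|+\|u'-u\|\le C(\zeta+\epsilon^2),\tag{11}$$

$$A'=\mathcal PA_L+Y+Y',\qquad\|Y'\|\le C(\zeta+\epsilon^2)(\epsilon+\|\mu\|),\tag{12}$$

*where*

$$Y(t)=\int_0^\infty dv\,(\mathcal P-1)\big[A_u(t+v)A_u(t)\big].\tag{13}$$

*Proof.* We estimate the rescaled vertices in the norm $\|\cdot\|_{2h,5}$. The factors in (i) show that $R$ and the field-dependent part of $J$ then have norms at most $16/L=1/4$ times their old norms. The field-independent part of $J$ does not grow. We take $\delta$ and $\epsilon_*$ so small that the series in (5) and (6) converge geometrically.

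Operations (ii)–(iv) use (7) twice and the expansion once. The expansion costs a factor $2r\le e^r$. The weight $\sigma=4$ in (6) thus leaves the required weight $\sigma=1$.

The terms with $k=1$ leave $L\mu$ and $A_u$ unchanged, since the covariance is diagonal and $u$ is antisymmetric. By (3), they contribute at most $\zeta/4$ to $\zeta'$, because the field-independent part of $J$ is removed into $Z$. Their contributions to $J_{10}$, $\mu'-L\mu$ and $u'-u$ are $O(\zeta)$.

In a term with $k\ge2$ the first and last arguments depend on the fields. By Lemma 1 these terms sum to $O(\epsilon^2)$. After removing $B_2(A_u,IA_u)$, the remaining ones sum to $O((\zeta+\epsilon^2)(\epsilon+\|\mu\|))$. The removed term yields $Y$.

It follows that $\|Z-1\|_{h,3}\le C(\zeta+\epsilon^2)$. Replacing $Z$ by $1$ in (10) changes $A'$ and $J'$ by $O((\zeta+\epsilon^2)(\epsilon+\|\mu\|))$. For small $\delta$ and $\epsilon_*$ this proves (11) and (12). Continuity follows from the uniform convergence of the series. ∎

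Thus $\mu$ is relevant and $u$ is marginal, and all other terms are contracted.

## V. RENORMALIZATION GROUP FOR AN IMPURITY IN A FERMI GAS

### A. Hamiltonian and state

The gas consists of $\nu$ chiral Majorana fields on a line, with unit velocity, free Hamiltonian $H_0$, and $\{\gamma_a(x),\gamma_b(x')\}=2\pi\delta_{ab}\delta(x-x')$. A complex fermion counts as two such fields. The impurity couples to $\gamma_a=\int Df(Dx)\gamma_a(x)\,dx$, where $f$ is real, smooth, supported in $[-\frac12,\frac12]$, and has integral $1$. We put $w=|\hat f|^2$, so that $w$ is even and $w(0)=1$.

The gas starts in the quasi-free state with

$$\langle\gamma_a(t)\gamma_b(0)\rangle=\delta_{ab}\big[\tfrac12\Delta(t)-iK_a(t)\big],\qquad K_a(t)=\int_0^\infty w(\omega/D)\,\phi_a(\omega/T)\sin\omega t\,d\omega .\tag{14}$$

The anticommutator $\Delta(t)=\int w(\omega/D)e^{-i\omega t}d\omega$ vanishes for $|t|\ge1/D$. The functions $\phi_a$ are smooth and odd, with $|\phi_a|\le1$. We require that $1-\phi_a$ and all its derivatives decay faster than any power at $+\infty$.

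The occupation at energy $\omega$ is $[1-\phi_a(\omega/T)]/2$. Equilibrium corresponds to $\phi_a(x)=\tanh(x/2)$. Leads at different temperatures and nonthermal distributions are also allowed, and $T$ then sets the width of the distributions. The ground state $\Omega$ is obtained by replacing $\phi_a$ by $1$ in (14). We mark its quantities with a circle, as in $K_\circ$.

The impurity has $d$ degenerate states, and

$$H=H_0+V,\qquad V=\frac i2\sum_{ab}G_{ab}\,\gamma_a\gamma_b,\qquad G_{ab}=-G_{ba}=G_{ab}^\dagger,\tag{15}$$

with $d\times d$ matrices $G_{ab}$. We make two assumptions.

* **(S)** $V$ is invariant under a group that acts by real rotations on the index $a$ and unitarily and irreducibly on $\mathbb C^d$. Projective actions are allowed.
* **(E)** Only multiples of the identity commute with all $G_{ab}$.

Assumption (S) prevents the interaction from splitting the impurity levels. The state (14) need not be symmetric.

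Let $\Phi_t$ be the reduced dynamics of the impurity for product initial states. Write ${\rm ad}\,G=[G,\cdot\,]$, and define

$$\beta(G)_{ab}=-i\sum_c[G_{ac},G_{cb}],\tag{16}$$

$$\mathcal D[G]=-\frac\pi2\sum_{a<b}\Theta_{ab}\,({\rm ad}\,G_{ab})^2,\qquad\Theta_{ab}=T\int_0^\infty(1-\phi_a\phi_b)\,dx>0 .\tag{17}$$

The generator (17) is the golden-rule generator of a wide band, and $\Theta_{ab}=2T$ in equilibrium. The function (16) is what the second-order effective Hamiltonian of Refs. [1,3] gives for (15). There, eliminating a shell of width $d\Lambda$ adds $\sum G_{ac}G_{cb}\gamma_a\gamma_b\,d\Lambda/\Lambda$ to $V$.

**Theorem 1.** *Fix $f$, the $\phi_a$, and couplings $G^0$ satisfying (S) and (E). Suppose that the solution of*

$$dG/ds=\beta(G),\qquad G(0)=G^0,$$

*exists on $[0,s_0]$. Then there are $\lambda_0,C>0$ such that, for bare couplings $\lambda G^0$ with $0<\lambda\le\lambda_0$, and for all $0<T<D$ with $s=\lambda\ln(D/T)\le s_0$,*

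$$\sup_{t\ge0}\big\|\Phi_t-\exp\big(t\,\mathcal D[\lambda G(s)]\big)\big\|\le C\,(\lambda+T/D).\tag{18}$$

The proof occupies the rest of this section. Constants depend only on the fixed data.

### B. Mode elimination

Let $\mathcal V$ be the $d\times d$ matrices with the Hilbert–Schmidt norm. Since $V$ is bounded, the Dyson series for $\Phi_t$ converges. By Wick's theorem it is the average of $(1-IA)^{-1}\theta$, with

$$A=\tfrac12\sum_\pm\sum_{ab}\pm\,G^\pm_{ab}\,\psi_{a\pm}\psi_{b\pm}.$$

The label $\pm$ denotes the forward or backward branch of the time contour, and $G^\pm$ is multiplication from the left or right. The covariance is $-iK_a+\Delta/2$ if the first field is later on the contour, and $-iK_a-\Delta/2$ otherwise.

Put $\delta K_a=K_a-K_\circ$. Integration by parts in (14) gives, for $j\le3$ and $T\le D$,

$$K_\circ=\frac1t+O\Big(\frac1{D^2|t|^3}\Big),\qquad|\partial^jK_\circ|\le\frac C{|t|^{1+j}},\qquad|\partial^j\delta K_a|\le\frac{C\,T^{1+j}}{(1+T|t|)^{1+j}}.\tag{19}$$

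Since $\delta K_a$ is odd, we also have $|\delta K_a(t)|\le CT^2|t|$.

Let $\ell_n=L^n/D$, and let $N\ge1$ be the first index with $T\ell_N\ge1$. Choose a smooth even $\chi$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$, and put $\chi_n(t)=\chi(t/\ell_n)$. The covariance that remains after step $n$ is $-iK^{(n)}_a$, with

$$K_a^{(n)}=\begin{cases}(1-\chi_n)K_\circ+\delta K_a,&0\le n<N,\\ (1-\chi_n)K_a,&n\ge N.\end{cases}\tag{20}$$

Step $n\ge1$ removes $-i(K^{(n-1)}-K^{(n)})$, which has range $\ell_n$. By (19), the removed and remaining covariances are uniformly bounded in $H^3$ when time is measured in units of $\ell_n$. Note that the steps $n<N$ do not depend on the state of the gas.

Step $0$ starts from the unit $\ell_{-1}$ and removes $-i\chi_0K_\circ\pm\Delta/2$, which has range $\ell_0$. The remainder is the same on both branches, so we substitute $\psi_{a\pm}=\psi_a+\xi_{a\pm}$.

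This first covariance is discontinuous, but it has a moment bound. It is the difference of $-iK^{(0)}_\circ$ and the full contour covariance of the ground state. The moments of the latter are, up to sign, expectation values of products of the bounded operators $\gamma_a(t)$. No derivatives of $\xi$ occur in this step, and coinciding vertex times form a null set. The proof of (11) therefore applies, with $\mu_{-1}=0$, $\zeta_{-1}=0$, and $u_{-1}$ equal to ${\rm ad}$ of the bare couplings.

All vertices produced have their range in the traceless matrices. In step $0$, the covariance of the latest vertex with any earlier field is the same on both branches. Its two branches therefore cancel under the trace. In later steps the leftmost factor of every term is an old vertex.

Let $\mathbb E_n$ denote the average over $-iK^{(n)}$. After step $n$, with time measured in units of $\ell_n$, we have the exact representation

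$$\Phi=\mathbb E_n\big[(1-IA_n-J_n)^{-1}\big]\Big|_{\psi=0}\,z_n,\qquad z_n=Z_n\cdots Z_0\,\theta .\tag{21}$$

We shall also need the matrix

$$\Psi_\tau=\langle\Omega|e^{-\tau(H-E)}|\Omega\rangle,\qquad E\in\mathbb C,$$

on $\mathcal V=\mathbb C^d$. After the substitution $\gamma=e^{i\pi/4}\psi$, its Dyson series has the vertex (9) with $\mu=E$, $R=0$, and $u$ equal to the bare couplings. Its covariance is $-iK_E$, where

$$K_E(\tau)={\rm sgn}(\tau)\int_0^\infty w(\omega/D)\,e^{-\omega|\tau|}\,d\omega .$$

For $\tau\ne0$ this function obeys the same estimates (19) as $K_\circ$. The moment bound for step $0$ holds because $H_0\ge0$. So the whole construction applies to $\Psi$ as well. We call the trajectories for $\Phi^\circ$ and for $\Psi$ the *ground-state trajectories*.

### C. Flow of the interaction

We bound the couplings by a sequence $\epsilon_k$ with $0.99\le\epsilon_{k+1}/\epsilon_k\le1.01$. We put $\epsilon=\epsilon_N$, and let $n_*$ be the first index with $\ell_{n_*}\ge1/(\epsilon^3T)$. Thus $n_*-N=O(\ln(1/\epsilon))$. The small parameter is

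$$\eta=\max_{k\le n_*}\epsilon_k+\sum_{k\le n_*}\epsilon_k^2 .$$

For Theorem 1, extend $G(s)$ to a slightly larger interval $[0,s_1]$. Take every $\epsilon_k$ equal to $\lambda$ times a constant exceeding twice the norms of $G(s)$ and ${\rm ad}\,G(s)$ on that interval. For small $\lambda$ we have $\lambda n_*\ln L\le s_1$ and $\eta=O(\lambda)$. Varying $\epsilon_k$ will be needed in Sec. VI.

Call a trajectory *controlled up to $n$* if $\|u_k\|\le\epsilon_k$ and $\|\mu_k\|\le\delta$ for all $k\le n$. By induction, (11) then gives

$$\zeta_k\le C\epsilon_k^2,\qquad\sup_{t\ge0}\|z_k(t)-1\|\le C\eta,\qquad\|\mu_k\|\le C\epsilon_k^2+L^{k-n}\|\mu_n\|.\tag{22}$$

The last bound follows by solving the recursion for $\mu$ backwards from $n$. It implies $\sum_{k\le n}\|\mu_k\|\le C\eta+2\delta\le1$, if $\delta$ and $\eta$ are small.

In the norm $|\cdot|_h$, the inverse in (21) differs from $(1-I\mu_n)^{-1}$ by $O(\epsilon_n)$. Hence

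$$\|\Phi_t-\exp(t\mu_n/\ell_n)\|\le C\eta\qquad(0\le t\le\ell_n),\tag{23}$$

and the same holds for $\Psi$.

To follow the flow, we use the Wick-ordered coefficients. Evaluate $\mathbb E_nA_n$ on time-independent fields, and write it as

$$\mathbb E_nA_n=\ell_nm_n+\tfrac12\sum_{ab}\hat u_{n,ab}\,\psi_a\psi_b+\dots$$

By (3), $\ell_nm_n-\mu_n$ and $\hat u_n-u_n$ are $O(\zeta_n)$.

Up to rescaling, $\mathbb E_n\mathcal P=\mathbb E_{n-1}$. The first term in (12) therefore leaves $m$ and $\hat u$ unchanged. The average of (13) contains two kinds of terms. A single contraction gives

$$-i\sum_{abc}u_{ac}u_{cb}\,\psi_a\psi_b\int_0^\infty\big(K_c^{(n-1)}-K_c^{(n)}\big)\,dt .$$

For a ground-state trajectory the integral equals $\ln L+O(L^{-2n})$, by (19). Antisymmetrizing in $a$ and $b$, we obtain for $n\ge1$

$$\hat u_n=\hat u_{n-1}+\beta(\hat u_{n-1})\ln L+O\big(\epsilon_n^2\,[\epsilon_n+\|\mu_{n-1}\|+L^{-2n}]\big).\tag{24}$$

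This is the one-loop equation, with a bound on the sum of all higher orders.

The double contraction gives, for any state,

$$m_n-m_{n-1}=\sum_{a<b}(u_{n-1,ab})^2\big(\Pi^{ab}_{n-1}-\Pi^{ab}_n\big)+\ell_n^{-1}\,\mathbb E_nY_n'\big|_{\psi=0},\qquad\Pi_n^{ab}=\int_0^\infty K_a^{(n)}K_b^{(n)}\,dt .\tag{25}$$

We now solve (24). There are $O(1/\lambda)$ steps, so the error terms sum to $O(\lambda^2)$. The Lipschitz constant of one step is $1+O(\lambda)$. Also $\beta({\rm ad}\,G)={\rm ad}\,\beta(G)$. The discrete Gronwall inequality therefore gives

$$u_k=\lambda\,{\rm ad}\,G(\lambda k\ln L)+O(\lambda^2)\tag{26}$$

for $\Phi^\circ$, and the same formula without ${\rm ad}$ for $\Psi$. If the trajectory is controlled up to $n<n_*$, this holds for $k\le n+1$, and it implies $\|u_{n+1}\|\le\epsilon_{n+1}$. Control can thus be lost only through $\mu$.

### D. Absence of dissipation in the ground state

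Step $0$ generates a rate $\mu_0/\ell_0$ of order $\lambda^2D$, whereas the true rate is of order $\lambda^2T$. The difference must cancel against later steps, to all orders in $\lambda$. We deduce this cancellation from the positivity of the energy.

**Lemma 4.** *For small $\eta$, the trajectory for $\Phi^\circ$ is controlled up to $n_*$, and*

$$\|\mu_k^\circ\|\le C\epsilon_k^2+\delta L^{k-n_*}\qquad(k\le n_*).\tag{27}$$

*Proof.* We first tune $E$ in $\Psi$. All our operations respect the symmetry (S). By Schur's lemma, each $\mu_k$ of this trajectory is a complex number.

Given numbers $x_{-1},\dots,x_{n_*-1}$ with $|x_k|\le C_1\epsilon_k^2$, run the recursion with $\mu_k$ replaced by $x_k$ before each step. Since $\sum|x_k|\le1$, the solution of (24) is unaffected, and $\|u_k\|\le\epsilon_k$ throughout. Step $k+1$ returns the value $Lx_k+F_k(x)$, with $F_k$ continuous. By (11), $|F_k|\le C\epsilon_k^2$ with $C$ independent of $C_1$. We take $C_1=C$.

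With $x_{n_*}=0$, the map $x_k\mapsto[x_{k+1}-F_k(x)]/L$ sends this polydisc into itself. Brouwer's theorem gives a fixed point. It is a true trajectory, with $E=x_{-1}/\ell_{-1}$ and $\mu_{n_*}=0$. By (23), $\|\Psi_\tau-1\|\le C\eta$ for $0\le\tau\le\ell_{n_*}$.

Take a unit vector $\varphi\in\mathbb C^d$. Let $\pi_\varphi$ be the spectral measure of $\frac12\ell_{n_*}(H-{\rm Re}\,E)$ in the vector $\varphi\otimes\Omega$. Taking the modulus of $\langle\varphi|\Psi_\tau|\varphi\rangle$ gives $\int e^{-jx}\,d\pi_\varphi=1+O(\eta)$ for $j=1,2$. Hence

$$\int(1-e^{-x})^2\,d\pi_\varphi(x)=O(\eta).$$

For real $x$ and $0\le\tau\le2$ we have $|1-e^{-i\tau x}|\le\min(2,2|x|)\le4|1-e^{-x}|$. Up to a phase, the real-time evolution therefore moves $\varphi\otimes\Omega$ by at most $C\sqrt\eta$ during the time $\ell_{n_*}$. It follows that

$$\|\Phi_t^\circ-1\|\le C\sqrt\eta\qquad(0\le t\le\ell_{n_*}).$$

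Now suppose that $n\le n_*$ is the first index with $\|\mu_n^\circ\|>\delta/(2L)$. By (11), $\|\mu^\circ_n\|\le\delta$, so the trajectory is controlled up to $n$. Equation (23) at $t=\ell_n$ gives $\|e^{\mu_n^\circ}-1\|\le C\sqrt\eta$. But the left side is at least $\|\mu_n^\circ\|/2>\delta/(4L)$, which is impossible for small $\eta$.

So no such index exists, and (27) follows from (22). ∎

### E. Dissipation

We return to the state (14). Its trajectory coincides with that of $\Phi^\circ$ for $n<N$. On this range Lemma 4 gives $\|\mu_n\|\le C\epsilon_n^2$.

For $n\ge N$ we apply Lemma 3 with the constant bound $2\epsilon$. By (11), as long as the trajectory is controlled,

$$\|u_n-u_{N-1}\|\le C\epsilon^2(n-N+1),\qquad\|\mu_n\|/\ell_n\le C\epsilon^2T .$$

Let $\bar n$ be the last index with $\ell_{\bar n}\le c/(\epsilon^2T)$. If the constant $c$ is small enough, these bounds show inductively that the trajectory is controlled up to $\bar n$. For small $\epsilon$ we have $N\le\bar n\le n_*$.

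**Lemma 5.** *With $u=u_{N-1}$,*

$$\frac{\mu_{\bar n}}{\ell_{\bar n}}=-\frac\pi2\sum_{a<b}\Theta_{ab}\,u_{ab}^2+O\Big(\epsilon^3T+(\epsilon^2+\epsilon_0^2)\frac{T^2}D\Big).\tag{28}$$

*Proof.* We subtract from (25) the same equation for the ground state, and sum over $1\le n\le\bar n$. There are four contributions.

*End points.* By (27), $m^\circ_{\bar n}=O(\epsilon^3T)$. Also $m_{\bar n}=\mu_{\bar n}/\ell_{\bar n}+O(\epsilon^4T)$. For $n<N$, the averages $\mathbb E_n$ and $\mathbb E_n^\circ$ differ by the covariance $-i\,\delta K$. By (19), Lemma 2 applies to them with $\vartheta=C(T\ell_n)^2$. Applied to $R_0$, it gives $m_0-m_0^\circ=O(\epsilon_0^2T^2/D)$.

*Remainders with $n<N$.* The vertex $Y_n'$ is the same for both states, and its norm is $O(\epsilon_n^3)$. By Lemma 2 the difference of its averages contributes $O(\epsilon_n^3T^2\ell_n)$. These terms sum to $O(\epsilon^3T)$.

*Remainders with $n\ge N$.* On both trajectories $\|\mu_{n-1}\|/\ell_n\le C\epsilon^2T$. By (12), each remainder is $O(\epsilon^3/\ell_n+\epsilon^4T)$. There are $O(\ln(1/\epsilon))$ of them, so they too sum to $O(\epsilon^3T)$.

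*Second-order terms.* For $n<N$ the couplings of the two trajectories agree. They multiply

$$(\Pi_{n-1}-\Pi_n)-(\Pi^\circ_{n-1}-\Pi^\circ_n)=\int_0^\infty(\chi_n-\chi_{n-1})K_\circ\,(\delta K_a+\delta K_b)\,dt=O(T^2\ell_n).$$

For $n\ge N$ each bracket is separately $O(1/\ell_n)$. In both ranges the weights are thus $O(TL^{-|n-N|})$. The couplings change by $O(\epsilon_n^2)$ per step, so replacing all of them by $u$ costs $O(\epsilon^3T)$.

After this replacement the sum telescopes. Its upper end $\Pi_{\bar n}-\Pi_{\bar n}^\circ$ is $O(\epsilon^2T)$. Its lower end is

$$\Pi_0^{ab}-\Pi_0^\circ=\int_0^\infty(K_aK_b-K_\circ^2)\,dt+O(T^2/D)=-\frac\pi2\Theta_{ab}+O(T^2/D).$$

The last equality is Parseval's identity for the sine transform (14), together with $w(x)^2=1+O(x^2)$. ∎

### F. Long times

Put $\mathcal G=\ell_{\bar n}\mathcal D[\lambda G(s)]$ and $\Xi=\lambda+T/D$. We may assume that $\Xi$ is small, since (18) is trivial otherwise. By (22), (26) and (28), the vertex $X=A_{\bar n}-\mathcal G$ satisfies $\|X\|+\|J_{\bar n}\|\le C\,\Xi$.

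The operator $\mathcal G$ is self-adjoint and nonpositive. Its kernel is the commutant of the matrices $G_{ab}(s)$. This commutant does not depend on $s$, because the couplings that commute with a given matrix form a subspace invariant under the flow. By (E) and the compactness of $[0,s_0]$, we have $\|\mathcal G\|\le C$, and $\mathcal G\le-c'<0$ on the traceless matrices.

Let $\mathcal K$ be convolution with $e^{v\mathcal G}$. Then $(1-I\mathcal G)^{-1}=1+\mathcal{KG}$ and $(1-I\mathcal G)^{-1}I=\mathcal K$. Consequently

$$(1-IA_{\bar n}-J_{\bar n})^{-1}=(1-\mathcal T)^{-1}(1+\mathcal{KG}),\qquad\mathcal T=\mathcal KX+(1+\mathcal{KG})J_{\bar n}.$$

Both $X$ and $\mathcal G$ have their range in the traceless matrices, where $e^{v\mathcal G}$ decays exponentially. Hence $\|1+\mathcal{KG}\|_{h,0}\le C$ and $\|\mathcal T\|_{h,0}\le C\,\Xi$.

These norms contain no damping factor in time. We insert the last identity into (21), and use (3), the bound on $z_{\bar n}$ in (22), and $(1+\mathcal{KG})\theta=e^{t\mathcal G}$. This gives (18) uniformly in $t$, and proves Theorem 1. ∎

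## VI. EXAMPLES

### A. Kondo model

Let a spin $1/2$ couple to $n_c$ channels of spin-$1/2$ fermions,

$$V=g\,\mathbf S\cdot\sum_{j=1}^{n_c}c_j^\dagger\,\frac{\boldsymbol\sigma}2\,c_j .$$

Each component of $c_j$ has the form $(\gamma+i\gamma')/\sqrt2$. With this normalization, $g$ is the exchange constant times the density of states.

In terms of the $4n_c$ Majorana fields, $G=-ig\sum_iS^i\mathsf t^i$. The $\mathsf t^i$ are antisymmetric Hermitian matrices that obey the spin commutation relations, with ${\rm tr}\,\mathsf t^i\mathsf t^j=n_c\delta_{ij}$. Equation (16) becomes $dg/ds=g^2$. If all $\phi_a$ are equal, (17) acts on traceless matrices as multiplication by $-\frac\pi2n_c\Theta g^2$.

Theorem 1 covers the range $|g|\ln(D/T)\le s_0$, with $s_0<1$ if $g>0$. With a single coupling we can go much further.

**Theorem 2.** *Let all $\phi_a$ be equal, and put*

$$T_K=De^{-1/g},\qquad\Gamma=\frac{\pi n_c\,\Theta}{2\ln^2(T/T_K)} .$$

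*There are $g_0,C_0,C>0$, depending only on $n_c$, $f$ and $\phi$, such that the following holds. Let $0<|g|\le g_0$ and $0<T<D$. If $g>0$, assume also that $T\ge g^{-C_0}T_K$. Then for every initial spin state*

$$\sup_{t\ge0}\big|\langle\mathbf S\rangle_t-e^{-\Gamma t}\langle\mathbf S\rangle_0\big|\le C\,(\varepsilon+T/D),\tag{29}$$

*where $\varepsilon=|g|$ for $g<0$, and $\varepsilon=\ln(1/g)/\ln(T/T_K)$ for $g>0$.*

*Proof.* By rotation invariance $\Phi_t$ fixes the identity. We may therefore restrict $\mathcal V$ to the traceless matrices, which carry spin $1$. For $\Psi$ it carries spin $1/2$.

The ground-state trajectories are invariant under spin rotations and under the group $Sp(n_c)$, which commutes with the $\mathsf t^i$. The antisymmetric matrices that commute with $Sp(n_c)$ are spanned by the $\mathsf t^i$. An irreducible spin representation has only one vector operator, up to a factor. So on both trajectories $\hat u_k$ is described by a single complex number $\hat g_k$.

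Put $\bar g_k=g/(1-gk\ln L)$, and let $\epsilon_k$ be a sufficiently large constant times $|\bar g_k|$. Then $1/\bar g_N=\ln(T/T_K)+O(1)$. The hypotheses imply $|\bar g_k|\le2|\bar g_N|$ for $N\le k\le n_*$. Thus the $\epsilon_k$ are small and slowly varying. Also $\eta\le C\max(|g|,|\bar g_N|)\le C\varepsilon$.

As long as $\frac12\le|\hat g_k/\bar g_k|\le2$, Eq. (24) reads

$$1/\hat g_k=1/\hat g_{k-1}-\ln L+O\big(|\bar g_k|+\|\mu_{k-1}\|+L^{-2k}\big).$$

Summing, and using $\sum\|\mu_k\|\le1$, we find

$$|\bar g_k/\hat g_k-1|\le C|\bar g_k|\,\big(1+|\ln(\bar g_k/g)|\big)\le C\varepsilon .$$

For $g<0$ the last step uses $x(1+\ln(1/x))\le1$ on $(0,1]$. For $g>0$ we have $\varepsilon\le1/C_0$. So the induction closes for large $C_0$ and small $g_0$.

This estimate replaces (26), and Lemmas 4 and 5 apply unchanged. The relative error in (28) is $O(\epsilon+(1+\epsilon_0^2/\epsilon^2)\,T/D)$. For $g>0$ we have $\epsilon_0\le\epsilon$. For $g<0$ we use $(1+|g|\ln(D/T))^2\,T/D\le T/D+C|g|$. In both cases the relative error is $O(\varepsilon+T/D)$.

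Section V F, with $\mathcal G=-\ell_{\bar n}\Gamma$ and $\Xi=\varepsilon+T/D$, now gives (29). ∎

In equilibrium,

$$\Gamma=\frac{\pi n_cT}{\ln^2(T/T_K)} .$$

This is Korringa's law [17] with the running coupling. For ferromagnetic exchange it holds at arbitrarily low temperature. For antiferromagnetic exchange its error tends to zero whenever $T/D\to0$ and $\ln(T/T_K)\gg\ln(1/g)$. In both cases the ratio of the renormalized to the bare rate can be arbitrarily far from one.

### B. Biased quantum dot

Consider a spin that couples only to the even combination of two leads, with chemical potentials $\pm U/2$. This combination has

$$\phi(\omega/T)=\frac12\Big[\tanh\frac{\omega-U/2}{2T}+\tanh\frac{\omega+U/2}{2T}\Big],\qquad\Theta=T+\frac U2\coth\frac U{2T}.$$

For every fixed ratio $U/T$, Theorem 2 gives the relaxation rate

$$\Gamma=\frac{\pi}{2\ln^2(T/T_K)}\Big[T+\frac U2\coth\frac U{2T}\Big].$$

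This confirms, in that regime, the nonequilibrium Korringa rate of the perturbative theory [5,6].

### C. Anisotropic exchange

Let $V=\sum_ig_iS^ic^\dagger(\sigma^i/2)c$, with at least two nonzero couplings. Assumption (E) holds, and the rotations by $\pi$ about the three axes provide (S). The flow is $dg_x/ds=g_yg_z$, together with its cyclic permutations.

By Theorem 1, in equilibrium $\langle S^x\rangle$ relaxes at the rate

$$\Gamma_x=\frac\pi2\,T\,(g_y^2+g_z^2),$$

where the couplings are the running ones at scale $T$. The theorem applies equally to several channels with different anisotropies and different temperatures. Integrability is not used.

## VII. CONCLUSION

We have turned the Nakajima–Zwanzig projection into an exact renormalization group with a convergent step. Its marginal coefficient obeys the one-loop equation with a controlled remainder, and its relevant coefficient is the dissipative generator. Eliminating unpopulated modes renormalizes the interaction and produces no net dissipation. Eliminating populated modes produces the golden-rule rates at the renormalized couplings. For the class of models treated here, this answers Rau's question about transport coefficients in the affirmative at leading order, with an error bound that holds for all times.

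The result has definite limits. The interaction is localized and the gas is fermionic, so the homogeneous gases of Ref. [1] are not covered. The impurity levels are degenerate, and the distributions are particle–hole symmetric. Level splittings or general chemical potentials would require further terms of the flow to be computed. Finally, the region $T\lesssim T_K$ of the antiferromagnetic model lies outside the domain in which Lemma 3 proves convergence.
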